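\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\BCLE}{\mathrm{BCLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\e}{\varepsilon}

\title{The displacement exponent for the uniform rotor walk on the F-lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rotor walk leaves each vertex through its outgoing edges in cyclic order. On the square grid with independent uniform initial rotors, Priezzhev, Dhar, Dhar and Krishnamurthy (1996) predicted that in $t$ steps it travels a distance $t^{1/3}$ and visits $t^{2/3}$ sites. Florescu, Levine and Peres (2016) proved that $t^{2/3}$ is a lower bound for the range on periodic planar Eulerian graphs, and that the walk is recurrent on the orientation of the grid called the F-lattice. We determine the growth of the walk on this lattice. Its range is $t^{1-o(1)}$, its number of returns to the origin is asymptotic to an explicit multiple of $\log t$, and its maximal displacement is $t^{\nu+o(1)}$. The exponent $\nu=0.57141\ldots$ is given by the root of an elementary equation. It is smaller than the percolation hull value $4/7$, by less than $10^{-5}$. The proof identifies the successive excursions of the walk with balls in the adjacency graph of critical percolation loops, and computes the growth of these balls from the conformal radius law of the boundary conformal loop ensemble. It uses the recently announced convergence of square-lattice percolation loops to $\CLE_6$.
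\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The rotor walk, or Eulerian walker, was introduced in~\cite{PDDK96} as a model of self-organized criticality; see~\cite{HLMPPW08} for a survey. Each vertex serves its outgoing edges in a fixed cyclic order, so the only randomness lies in the initial positions of the rotors. The basic question is how fast the walk spreads when these positions are independent and uniform. For $\Z^2$, a heuristic in~\cite{PDDK96} gives a range of order $t^{2/3}$ filling a region of radius $t^{1/3}$.

Florescu, Levine and Peres~\cite{FLP16} proved that the range is at least of order $t^{2/3}$ on Eulerian graphs embedded periodically in the plane, whatever the initial rotors. They also related the uniform rotor walk on the F-lattice to critical bond percolation, and deduced that it is recurrent there. We know of no earlier result that determines the order of the range, the displacement or the number of returns on this lattice. In this paper we find all three; see Theorem~\ref{thm:walk}. The $t^{2/3}$ picture fails on the F-lattice: the walk is recurrent but superdiffusive, and its range is a fractal set of nearly linear size.

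Our method comes from the derivation of the bulk one-arm exponent for CLE percolations by Liu, Sun, Yu and Zhuang~\cite{LSYZ24}. They peel off boundary conformal loop ensembles (BCLE) one after another. The logarithm of the conformal radius is then a random walk with an explicit moment generating function, and the exponent solves an elementary equation. We show that each excursion of the rotor walk adds one such layer of loops.

\subsection{Displacement, range and returns of the rotor walk}

The \emph{F-lattice}, also known as the L-lattice, is the following orientation of $\Z^2$. If $i+j$ is even, the horizontal edges at $(i,j)$ point out of it and the vertical edges point into it. If $i+j$ is odd, the roles are exchanged. The \emph{uniform rotor walk} $(X_t)_{t\ge0}$ starts at $0$. On its first departure from a vertex it chooses one of the two outgoing edges by a fair coin. On every later departure it takes the outgoing edge that it did not take the previous time.

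Let $\lambda_*$ be the solution in $(0,\frac14)$ of
\begin{equation}\label{eq:root}
1+2\cos\Big(\frac\pi3\sqrt{1+12\lambda}\Big)=2e^{-\sqrt3\pi(2-\lambda)}.
\end{equation}
It exists and is unique, since on $[0,\frac14]$ the left side decreases from $2$ to $0$ while the right side is increasing with values in $(0,2)$. Set
\[
\mu=\sqrt3\,\pi,\qquad d_*=2-\lambda_*\approx1.750027.
\]

\begin{theorem}\label{thm:walk}
Almost surely, as $t\to\infty$,
\begin{align}
\max_{s\le t}|X_s|&=t^{1/d_*+o(1)},\label{eq:disp}\\
\#\{s\le t:X_s=0\}&=\Big(\frac{2}{\mu d_*}+o(1)\Big)\log t,\label{eq:returns}\\
\#\{X_0,\dots,X_t\}&\ge\Big(\frac{\mu d_*}{2}+o(1)\Big)\frac{t}{\log t}.\label{eq:range}
\end{align}
Moreover, the hitting time $H_x$ of a vertex $x$ satisfies $\log H_x/\log|x|\to2d_*$ in probability as $|x|\to\infty$.
\end{theorem}

Numerically $1/d_*\approx0.571420$, whereas $4/7\approx0.571429$. By~\eqref{eq:disp} and~\eqref{eq:range}, when the walk first reaches distance $R$ it has visited $R^{d_*+o(1)}$ sites.

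The proof uses the conformal invariance of critical bond percolation on the square lattice, in the form stated as Theorem~\ref{thm:conv} below. This is a result of the recent preprint~\cite{OAI26}, and we do not reprove it. A reader who prefers not to rely on that preprint should read Theorems~\ref{thm:walk} and~\ref{thm:ball} as conditional on Theorem~\ref{thm:conv}, which is the case $q=1$ of the FK conformal invariance conjecture.

\subsection{Growth of balls in the graph of percolation loops}

At each vertex of the F-lattice, pair the two incoming edges with the two outgoing edges in one of the two possible ways, independently and uniformly. This splits the edges into loops, which are the interfaces of a critical bond percolation. Let $A_0=\{0\}$, and let $A_n$ be the set of vertices of all loops that pass through $A_{n-1}$. Thus $A_n$ is a ball in the graph whose nodes are the loops, two loops being adjacent when they share a vertex.

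\begin{theorem}\label{thm:ball}
Almost surely,
\begin{equation}\label{eq:ball}
\lim_{n\to\infty}\frac1n\log\max_{v\in A_n}|v|=\mu,\qquad
\lim_{n\to\infty}\frac1n\log|A_n|=\mu d_*.
\end{equation}
Moreover, $\min\{n:x\in A_n\}/\log|x|\to2/\mu$ in probability as $|x|\to\infty$.
\end{theorem}

In Section~\ref{sec:walk} we couple the two models so that $A_n$ is the range of the walk at its $2n$-th return to the origin. Theorem~\ref{thm:walk} then follows from Theorem~\ref{thm:ball}.

\subsection{Proof of Theorem~\ref{thm:ball} based on the boundary CLE}\label{subsec:idea}

Remove from a $\CLE_6$ in the unit disk all the loops that touch the boundary. Let $e^{-T}$ be the conformal radius, seen from $0$, of the remaining component that contains $0$. The function $\Lambda(\lambda)=\log\E[e^{\lambda T}]$ is known exactly; see~\eqref{eq:M}. It satisfies $\Lambda'(0)=\mu$, and~\eqref{eq:root} is the equation
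\begin{equation}\label{eq:balance}
\Lambda(\lambda)=\mu(2-\lambda).
\end{equation}
Here is the reason for this equation. The ball spends $k$ layers moving outward, and reaches the scale $r=e^{\mu k}$ by the law of large numbers. It then has $n-k$ layers left to descend to individual vertices. There are about $r^2$ vertices to choose from, so the descent can be atypically fast. For each $\lambda$, the number of vertices reached in this way is at most about
\[
r^{2-\lambda}e^{(n-k)\Lambda(\lambda)}=\exp\big(k\mu(2-\lambda)+(n-k)\Lambda(\lambda)\big).
\]
When~\eqref{eq:balance} holds, this bound does not depend on $k$, and we show that it is attained for a suitable $k$. Taking $k=n$ would give only the dimension $7/4$ of a single loop.

Two points need care. Scaling limits control only a bounded range of scales, whereas we need large deviations down to the lattice spacing. We handle this by writing the graph distance as a first-passage time with local costs, which can be compared across scales in both directions. We also need the almost sure volume, which is not given by its expectation. For this we combine a second moment bound with many independent trials.

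Several ingredients come from earlier work. The coupling of first exits with percolation and the basic properties of excursions are from~\cite{FLP16}; see also~\cite{AH12}. The law of $T$ is due to Ang, Sun, Yu and Zhuang~\cite{ASYZ25} and is a special case of~\cite[Theorem 1.8]{LSYZ24}. The use of six arms to compare touching in the lattice and in the continuum follows~\cite{CN06,KSL25}. Conformal radii of nested loops were used to compute a first-passage time constant by Yao~\cite{Yao18}, and large deviations of nesting by Miller, Watson and Wilson~\cite{MWW16}.

Section~\ref{sec:walk} reduces Theorem~\ref{thm:walk} to Theorem~\ref{thm:ball}. Section~\ref{sec:cle} treats chains of $\CLE_6$ loops, and Section~\ref{sec:lattice} transfers the estimates to the lattice. Theorem~\ref{thm:ball} is proved in Section~\ref{sec:proof}.

\subsection{Outlook and perspectives}

\begin{itemize}
\item Our argument relies on the loops being critical. It says nothing about the rotor walk on the undirected grid or on the Manhattan lattice.
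\item The time needed to cover a whole disk should be governed by $\Lambda(\lambda)$ for negative $\lambda$. Our estimates for slow descents are not sharp enough to prove this.
\item The graph distance on non-simple CLE is used in~\cite{KKMT26} to study a conformally invariant metric on $\CLE_4$. It would be interesting to have analogs of Theorem~\ref{thm:ball} for the FK models with $q\in(1,4]$.
\end{itemize}

\section{Percolation loops and the rotor walk}\label{sec:walk}

We first describe the loops and their graph distance. We then identify the excursions of the walk and derive Theorem~\ref{thm:walk}. Throughout, $B(x,r)=\{v\in\Z^2:|v-x|<r\}$, so that $B(x,1)=\{x\}$. A closed curve \emph{surrounds} a point if it has nonzero winding number around it. The constants $c,C\in(0,\infty)$ may change from line to line.

\subsection{The loop distance as a first-passage time}

The F-lattice is the oriented medial lattice of a rotated square lattice. Each of its vertices is the midpoint of an edge of that lattice, and the two pairings at the vertex correspond to this edge being open or closed. So the loops are the interfaces between the open and the dual-open clusters of bond percolation with $p=\frac12$. They are almost surely finite, they do not cross, and without orientation their law is invariant under the translations of $\Z^2$. We use two standard estimates.

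\begin{enumerate}[(P1)]
\item For large $r$ and $R\ge\frac32r$, the probability that no loop contained in $\{r<|z-x|<R\}$ surrounds $x$ is at most $(r/R)^c$. This follows from the Russo--Seymour--Welsh bounds, since some loop separates any open circuit from any dual-open circuit around it.
\item Consider six edge-disjoint arms across an annulus of radii $r<R$, five of which have the cyclic pattern (open, open, dual, open, dual) or its color reversal. They exist with probability at most $C(r/R)^{2+c}$. This follows from the five-arm exponent $2$~\cite{KSZ98,DMT21}, the one-arm bound and Reimer's inequality~\cite{Rei00}.
\end{enumerate}

A \emph{chain of length $m$} is a sequence of loops $\ell_0,\dots,\ell_m$, with repetitions allowed, in which consecutive loops intersect. For $U,V\subset\Z^2$, let $D(U,V)$ be the least length of a chain such that $\ell_0$ meets $U$ and $\ell_m$ meets $V$. For $n\ge1$ we have
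\begin{equation}\label{eq:An}
A_n=\{v:D(0,v)\le n-1\}.
\end{equation}

There is a local description of $D$. Given a nearest-neighbor path, which need not respect the orientation, define its \emph{cost} as the number of interior steps at which the edge of arrival is not paired with the edge of departure. The cost depends only on the pairings at the interior vertices of the path. A path of cost $m$ consists of $m+1$ arcs of loops, and a chain of length $m$ contains a path of cost at most $m$ from any vertex of $\ell_0$ to any vertex of $\ell_m$. Hence $D(U,V)$ is the least cost of a path from $U$ to $V$.

For $r\ge1$ and $R>0$, set
\[
Y(x;r,R)=D\big(B(x,r),\Z^2\setminus B(x,R)\big)
\]
if $R>r$, and $Y(x;r,R)=0$ otherwise. A crossing path has a crossing subpath whose interior vertices lie in $B(x,R)\setminus B(x,r)$. This gives the following property.

\begin{enumerate}[(P3)]
\item $Y(x;r,R)$ depends only on the pairings in $B(x,R)\setminus B(x,r)$. If a path crosses several disjoint annuli of this form, then its cost is at least the sum of the corresponding variables $Y$, and these variables are independent.
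\end{enumerate}

\subsection{Excursions of the walk}

We construct the walk from the pairings. The first departure from $0$ is decided by an extra fair coin. When the walk first arrives at a vertex $v\ne0$, it leaves by the edge paired with its edge of arrival. Later departures alternate. The pairing at $v$ is not examined before the first arrival at $v$, so this is the uniform rotor walk.

Let $t_0=0$ and let $t_n$ be the time of the $2n$-th return to $0$. The \emph{$n$-th excursion} is the walk between the times $t_{n-1}$ and $t_n$.

\begin{proposition}\label{prop:excursion}
Almost surely, for every $n\ge1$ we have $t_n<\infty$, and the $n$-th excursion traverses each edge of each loop through $A_{n-1}$ exactly once, and no other edge. In particular $\{X_0,\dots,X_{t_n}\}=A_n$.
\end{proposition}

\begin{proof}
We argue by induction, assuming that $t_{n-1}<\infty$ and $\{X_0,\dots,X_{t_{n-1}}\}=A_{n-1}$.

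No edge is used twice in the $n$-th excursion. Otherwise, consider the first repetition, and let $v$ be the tail of the repeated edge. Departures alternate, so this is the third departure from $v$ in the excursion. The excursion leaves $0$ only twice, so $v\ne0$. Then $v$ has been entered three times in the excursion, and one of its two incoming edges was repeated earlier. This is a contradiction.

At a vertex outside $A_{n-1}$, the first passage follows the pairing by construction. A second passage uses the two remaining edges, so it also follows the pairing. The excursion therefore changes loops only at vertices of $A_{n-1}$, and it stays on the loops through $A_{n-1}$. These loops have finitely many edges, so $t_n<\infty$.

Call a vertex \emph{full} if the excursion uses all four of its edges. Since the excursion is closed, it is enough that it uses both outgoing edges. The origin is full. For $v\in A_{n-1}\setminus\{0\}$, let $(v,w)$ be the edge of the last departure from $v$ before time $t_{n-1}$. Suppose that $w$ is full. Then the excursion uses $(v,w)$. Its first departure from $v$ is along the other outgoing edge, so $v$ is full. Following last departures from any vertex of $A_{n-1}$ leads to $0$, because their times increase. Hence every vertex of $A_{n-1}$ is full.

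It follows that at every vertex, the set of edges of the excursion is closed under the pairing. So this set is a union of loops, and it contains all the loops through $A_{n-1}$.
\end{proof}

\subsection{Derivation of Theorem~\ref{thm:walk} given Theorem~\ref{thm:ball}}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
By Proposition~\ref{prop:excursion}, $|A_n|\le t_n-t_{n-1}\le2|A_n|$. So~\eqref{eq:ball} gives
\begin{equation}\label{eq:tn}
\log t_n=(\mu d_*+o(1))n\qquad\text{almost surely.}
\end{equation}
Given $t$, choose $n$ with $t_n\le t<t_{n+1}$. Then $n\sim\log t/(\mu d_*)$.

The range at time $t$ lies between $A_n$ and $A_{n+1}$, so the first limit in~\eqref{eq:ball} gives~\eqref{eq:disp}. The number of visits to $0$ is $2n+O(1)$, which gives~\eqref{eq:returns}. Each vertex is left at most twice in each excursion, so the range has at least $t/(2n+2)$ vertices. This gives~\eqref{eq:range}. Finally, if $x\ne0$ and $n=\min\{k:x\in A_k\}$, then $t_{n-1}<H_x\le t_n$. The last claim follows from~\eqref{eq:tn} and the last statement of Theorem~\ref{thm:ball}.
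\end{proof}

\section{Chains of $\CLE_6$ loops}\label{sec:cle}

In this section we state the continuum inputs and deduce two estimates on chains.

\subsection{The scaling limit and the boundary CLE}

Let $\Gamma$ be the nested whole-plane $\CLE_6$, which is the scaling limit of the loops of critical site percolation on the triangular lattice~\cite{CN06,She09}. Its loops do not cross, and for each $\e>0$ only finitely many have spherical diameter larger than $\e$.

\begin{theorem}[\cite{OAI26}, case $q=1$]\label{thm:conv}
The loops of critical bond percolation on the square lattice, rescaled by $1/R$, converge in law to $\Gamma$ as $R\to\infty$. The topology is that of matchings. Two collections are $\e$-close if there is a one-to-one partial matching between them that covers all loops of spherical diameter larger than $\e$, and in which matched loops are within uniform spherical distance $\e$ up to reparametrization.
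\end{theorem}

Let $U\ni0$ be a simply connected domain carrying a nested $\CLE_6$. Remove from $U$ the closure of the union of the loops that touch $\partial U$, and let $U'$ be the component containing $0$. The Markov property of $\CLE_6$~\cite{CN06,She09,MSW17} says that, given $U'$, the loops that meet $U'$ form a nested $\CLE_6$ in $U'$. The same holds for $\Gamma$ in each of the following domains:
\begin{enumerate}[(a)]
\item the component containing $0$ of the unit disk $\D$, after removing the closure of the union of the loops that meet $\C\setminus\D$;
\item the component containing $0$ of the complement of the outermost loop that surrounds $0$ and is contained in $K\D$, for a fixed $K>1$.
\end{enumerate}

Write $\CR(U)$ for the conformal radius of $U$ seen from $0$. Recall that
\[
\dist(0,\partial U)\le\CR(U)\le4\,\dist(0,\partial U).
\]
By conformal invariance, the law of $T=\log(\CR(U)/\CR(U'))$ does not depend on $U$. The boundary-touching loops of $\CLE_6$ form a $\BCLE_6(0)$. For this ensemble,~\cite[Theorem 1.8]{LSYZ24} with $\kappa'=6$ and $\rho'=0$ states that each of the two orientations of $\partial U'$ contributes $\sin(\theta/3)/\sin\theta$ to $\E[e^{\lambda T}]$. Here $\lambda<\frac14$ and $\theta=\frac\pi2\sqrt{1+12\lambda}$. Therefore
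\begin{equation}\label{eq:M}
e^{\Lambda(\lambda)}=\E[e^{\lambda T}]=\frac{2}{1+2\cos\big(\frac\pi3\sqrt{1+12\lambda}\big)},\qquad 0\le\lambda<\tfrac14.
\end{equation}
Differentiating at $0$ gives $\E[T]=\sqrt3\pi=\mu$. Also,~\eqref{eq:root} is equivalent to~\eqref{eq:balance}.

Starting from a domain $U_0$ as in (a) or (b), set $U_{k+1}=U_k'$. Given $U_0$, the variable $\log(\CR(U_0)/\CR(U_m))$ has the law of $S_m$, a sum of $m$ independent copies of $T$.

\subsection{Estimates on chains}

Chains in $\Gamma$ are defined as on the lattice. Let $q_K$ be the probability that some loop of $\Gamma$ is contained in $\{1<|z|<K\}$ and surrounds $0$. By (P1), applied to a slightly thinner annulus, and Theorem~\ref{thm:conv}, we have $q_2>0$ and $q_K\to1$ as $K\to\infty$.

\begin{proposition}\label{prop:cle}
Let $m\ge0$ be an integer.
\begin{enumerate}[(i)]
\item Let $\lambda\in(0,\frac14)$ and $\e\in(0,1)$. The probability that a chain of length $m$ in $\Gamma$ joins $\C\setminus\D$ to $\e\overline\D$ is at most $C\e^\lambda e^{m\Lambda(\lambda)}$, where $C$ depends only on $\lambda$.
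\item Let $K,L>1$. With probability at least $q_K\,\PP[S_m>\log(KL)]$, there is a chain $\ell_0,\dots,\ell_m$ in $K\D$ such that $\ell_0$ lies in $\{1<|z|<K\}$ and surrounds $0$, and $\ell_m$ meets $L^{-1}\D$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take $U_0$ as in (a), and let $\ell_0,\dots,\ell_m$ be a chain such that $\ell_0$ meets $\C\setminus\D$. We claim that $\ell_k\cap U_k=\emptyset$ for all $k$. This is clear for $k=0$. Suppose it holds for $k-1$. If $\ell_k$ avoids $U_{k-1}$, it avoids $U_k$. Otherwise $\ell_k$ belongs to the $\CLE_6$ in $U_{k-1}$. Since it meets $\ell_{k-1}$, it touches $\partial U_{k-1}$, so again it avoids $U_k$.

If $\ell_m$ meets $\e\overline\D$, it follows that $\CR(U_m)\le4\e$. By Markov's inequality, this has probability at most
\[
(4\e)^\lambda\,\E[\CR(U_0)^{-\lambda}]\,e^{m\Lambda(\lambda)}.
\]
For $t<\frac12$, the event $\CR(U_0)\le t$ requires a loop that meets both $2t\D$ and $\C\setminus\D$. The polychromatic two-arm exponent is $\frac14$~\cite{SW01}, so this has probability at most $t^{1/4+o(1)}$. Hence $\E[\CR(U_0)^{-\lambda}]<\infty$.

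(ii) Take $U_0$ as in (b), and let $\ell_0$ be the loop that defines it. With probability $q_K$, this loop lies in $\{1<|z|<K\}$.

We claim that every point of $\partial U_k$ lies on the last loop of a chain of length $k$ in $K\D$ that starts from $\ell_0$. This is clear for $k=0$. A point of $\partial U_k$ either lies in $\partial U_{k-1}$, or lies in the closure of the union of the loops in $\overline{U_{k-1}}$ that touch $\partial U_{k-1}$. By local finiteness, a point of this closure that is on none of these loops lies in $\partial U_{k-1}$. The claim follows by induction.

Since $\CR(U_0)\le K$, the conditional probability that $\CR(U_m)<1/L$ is at least $\PP[S_m>\log(KL)]$. On this event $\partial U_m$ meets $L^{-1}\D$, and the claim gives the required chain.
\end{proof}

\section{Deviation estimates on the lattice}\label{sec:lattice}

We first transfer Proposition~\ref{prop:cle} to lattice annuli of bounded ratio, and then iterate over scales.

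\subsection{From the continuum to the lattice}

\begin{lemma}\label{lem:touch}
Fix $\e,K>0$. Let $G(\delta,R)$ be the event that two loops of diameter at least $\e R$ have no common vertex, but both meet some disk of radius $\delta R$ centered in $B(0,KR)$. Then $\lim_{\delta\to0}\limsup_{R\to\infty}\PP[G(\delta,R)]=0$.
\end{lemma}

\begin{proof}
There is a deterministic set of $O(\delta^{-2})$ points such that, on $G(\delta,R)$, each of the two loops $\ell,\ell'$ crosses at least twice the annulus of radii $2\delta R$ and $\e R/4$ around one of these points. Consider all the arcs of loops that cross this annulus. They cut it into an even number of sectors. Each arc has an open path along one side and a dual-open path along the other, so the sectors are alternately open and dual.

If there are at least six arcs, there are six alternating arms. Otherwise there are four arcs, two from $\ell$ and two from $\ell'$. Then there are two opposite sectors, each bounded by an arc of $\ell$ and an arc of $\ell'$. By symmetry we may assume that these sectors are open. In each of them the two open paths along the sides are edge-disjoint, since the midpoint of a common edge would be a common vertex of $\ell$ and $\ell'$. We obtain six arms with the pattern (open, open, dual, open, open, dual).

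In both cases (P2) applies. A union bound gives $\limsup_R\PP[G(\delta,R)]\le C\delta^c$.
\end{proof}

Let $E_x(\rho;K,L,m)$ be the event that there is a lattice chain $\ell_0,\dots,\ell_m$ such that $\ell_0$ lies in $\{\rho<|z-x|<K\rho\}$ and surrounds $x$, and $\ell_m$ meets $B(x,\rho/L)$.

\begin{lemma}\label{lem:transfer}
In the setting of Proposition~\ref{prop:cle},
\begin{align}
\limsup_{R\to\infty}\PP[Y(0;\e R,R)\le m]&\le C\e^\lambda e^{m\Lambda(\lambda)},\label{eq:tr-up}\\
\liminf_{\rho\to\infty}\PP[E_0(\rho;K,L,m)]&\ge q_K\,\PP[S_m>\log(KL)].\label{eq:tr-low}
\end{align}
\end{lemma}

\begin{proof}
Along any sequence of scales tending to infinity, we may assume that the convergence in Theorem~\ref{thm:conv} is almost sure.

Suppose that $Y(0;\e R,R)\le m$ infinitely often along the sequence. Choose crossing chains of length $m$ in which every loop meets $B(0,R)$. Along a subsequence, each of the $m+1$ rescaled loops converges to a loop of $\Gamma$ or to a point of $\overline\D$. Consecutive limits intersect. After discarding the points, we obtain a chain in $\Gamma$ of length at most $m$ that joins $\e\overline\D$ to $\C\setminus\D$. Now~\eqref{eq:tr-up} follows from Fatou's lemma and Proposition~\ref{prop:cle}(i).

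Next suppose that $\Gamma$ contains a chain as in Proposition~\ref{prop:cle}(ii). Its loops are uniform limits of rescaled lattice loops. The conditions on the first and the last loop are open, so they eventually hold on the lattice. Consecutive lattice loops have diameters of order $\rho$ and are at distance $o(\rho)$ from each other. By Lemma~\ref{lem:touch}, the probability that all this happens while two consecutive lattice loops have no common vertex tends to $0$. This proves~\eqref{eq:tr-low}.
\end{proof}

\subsection{Upper bound for cheap crossings}

\begin{proposition}\label{prop:upper}
For $\lambda\in(0,\frac14)$ and $\eta\in(0,\lambda)$, there is a constant $C$ such that for all $x\in\Z^2$, $r\ge1$ and $R>0$,
\begin{equation}\label{eq:laplace}
\E\big[e^{-\Lambda(\lambda)Y(x;r,R)}\big]\le C\,(r/R)^{\lambda-\eta}.
\end{equation}
Consequently, for each $\eta\in(0,1)$ there are constants $c,C$ such that
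\begin{equation}\label{eq:lln-low}
\PP\Big[Y(x;1,R)\le\frac{1-\eta}{\mu}\log R\Big]\le CR^{-c}\qquad\text{for all }R\ge1.
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda'=\lambda-\eta/2$. By~\eqref{eq:tr-up} with $\lambda'$ in place of $\lambda$, and dominated convergence,
\[
\limsup_{R\to\infty}\E\big[e^{-\Lambda(\lambda)Y(0;\e R,R)}\big]\le C\e^{\lambda'}\sum_{m\ge0}e^{-m(\Lambda(\lambda)-\Lambda(\lambda'))}.
\]
The sum is finite because $\Lambda$ is strictly increasing. So we can fix $\e$ and $R_0$ such that the expectation is at most $\e^{\lambda-\eta}$ for all $R\ge R_0$.

If $R>r$, the annulus $B(x,R)\setminus B(x,r)$ contains at least $\log(R/r)/\log(1/\e)-C$ disjoint concentric annuli of ratio $1/\e$ and outer radius at least $R_0$. Hence~\eqref{eq:laplace} follows from (P3). For $R\le r$ it is trivial.

For~\eqref{eq:lln-low}, choose $\lambda>0$ so small that $\Lambda(\lambda)\le(1+\eta/2)\mu\lambda$. Apply~\eqref{eq:laplace} with $\lambda\eta/4$ in place of $\eta$. Markov's inequality then bounds the probability by $CR^{-\lambda\eta/4}$.
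\end{proof}

\subsection{Construction of cheap paths}

The next estimates hold uniformly in the shape of the target curve $\gamma$. This will let us apply them after conditioning on a loop.

\begin{proposition}\label{prop:lower}
Let $\gamma$ be a deterministic closed lattice path that surrounds $x$, with $\dist(x,\gamma)\le R$. Let $\eta>0$.
\begin{enumerate}[(i)]
\item There are constants $c,C$, depending only on $\eta$, such that for $1\le r\le R$,
\[
\PP\Big[D(B(x,r),\gamma)>\frac{1+\eta}{\mu}\log\frac Rr+C\Big]\le C(r/R)^c.
\]
\item Let $\lambda\in(0,\frac14)$ and $b=1/\Lambda'(\lambda)$. If $R$ is larger than a constant depending only on $\lambda$ and $\eta$, then
\[
\PP\big[D(x,\gamma)\le(b+\eta)\log R\big]\ge R^{-\lambda+b\Lambda(\lambda)-\eta}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W_0$ be the vertex set of $\gamma$, and let $W_{k+1}$ be the set of vertices of the loops through $W_k$. These sets are finite, connected and increasing, and $D(v,\gamma)\le k$ for $v\in W_k$. The event $\{W_k=W\}$ depends only on the pairings in $W$. Let $\mathcal F_k$ be generated by $W_k$ and the pairings in $W_k$. Given $\mathcal F_k$, the other pairings are independent and uniform. Set $\rho_k=\dist(x,W_k)$, which is nonincreasing in $k$.

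\medskip\noindent\textbf{Step 1: one block.} Fix $K,L,m$, and a number $p<q_K\PP[S_m>\log(KL)]$. We claim that there is a constant $r_0=r_0(K,L,m,p)$ such that
\begin{equation}\label{eq:block}
\PP[\rho_{k+m+1}\le\rho_k/L\mid\mathcal F_k]\ge p\qquad\text{on the event }\{\rho_k\ge r_0\}.
\end{equation}
Resample the pairings in $W_k$ independently, and keep the others. The new configuration has the original law and is independent of $\mathcal F_k$. By~\eqref{eq:tr-low}, if $r_0$ is large, it belongs to $E_x(\rho_k;K,L,m)$ with conditional probability at least $p$. On this event it contains a path $P$ of cost at most $m$ that starts at some $v\in B(x,\rho_k/L)$, follows the chain to $\ell_0$, and then runs along the whole of $\ell_0$.

The path $P$ meets $W_k$. Suppose not. The set $W_k$ is connected and has a point at distance $\rho_k$ from $x$. So it lies in the component of $\C\setminus\ell_0$ containing $x$, which is bounded and simply connected. Hence $\gamma$ has winding number zero around the points of $\ell_0$. On the other hand $\gamma$ surrounds $v$. So $P$ meets $\gamma\subset W_k$, a contradiction.

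Stop $P$ at its first visit to $W_k$. The stopped path has no interior vertex in $W_k$, so its cost in the original configuration is also at most $m$. Therefore $v\in W_{k+m+1}$, which proves~\eqref{eq:block}.

Call the $j$-th block \emph{successful} if, for $k=(j-1)(m+1)$, either $\rho_k<r_0$ or $\rho_{k+m+1}\le\rho_k/L$. By~\eqref{eq:block}, the indicators of success dominate independent Bernoulli variables of parameter $p$. After $i$ successes, the distance from $x$ to the explored set is at most $\max(r_0,RL^{-i})$. Any vertex within distance $r_0$ of $x$ is joined to $x$ by a path of bounded cost.

\medskip\noindent\textbf{Step 2: proof of (i).} Let $\delta>0$ be small. Choose $K$ with $q_K>1-\delta$, and set $m=\lceil(1+\delta)\mu^{-1}\log(KL)\rceil$. By the law of large numbers, we can choose $L$ so large that
\[
\PP[S_m>\log(KL)]>1-\delta,\qquad m+1\le(1+2\delta)\mu^{-1}\log L.
\]
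Take $p=1-2\delta$. It suffices to have $i=\lfloor\log(R/r)/\log L\rfloor+1$ successes. By Hoeffding's inequality, they occur among the first $\lceil i/(1-3\delta)\rceil$ blocks except with probability $Ce^{-ci}$. In that case
\[
D(B(x,r),\gamma)\le\frac{1+2\delta}{1-3\delta}\cdot\frac1\mu\log\frac Rr+C.
\]
This proves (i) once $\delta$ is small enough.

\medskip\noindent\textbf{Step 3: proof of (ii).} Take $K=2$, $L=\frac12e^{m/b}$ and $p=\frac12q_2\,\PP[S_m>m/b]$. Since $1/b=\Lambda'(\lambda)$, Cram\'er's theorem gives, as $m\to\infty$,
\[
p=e^{-m(\lambda/b-\Lambda(\lambda))+o(m)}=L^{-\lambda+b\Lambda(\lambda)+o(1)},\qquad m+1=(b+o(1))\log L.
\]
Fix $m$ so that both error terms $o(1)$ are smaller than $\eta/2$ in absolute value. Let $i=\lceil\log R/\log L\rceil$. With probability at least $p^i$ the first $i$ blocks are successful, and then $D(x,\gamma)\le i(m+1)+C$. For large $R$ this gives (ii).
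\end{proof}

\section{Proof of Theorem~\ref{thm:ball}}\label{sec:proof}

In this section we fix
\[
\lambda=\lambda_*,\qquad a=\Lambda(\lambda)=\mu(2-\lambda)=\mu d_*,\qquad b=1/\Lambda'(\lambda),
\]
and we set
\begin{equation}\label{eq:beta}
\beta=2-\lambda+ab=a\,(\mu^{-1}+b).
\end{equation}
For an integer $R$, let $\gamma_R$ be the boundary of the square $[-R,R]^2$.

\subsection{The radius and the distance between two points}

We have $Y(0;1,R)\le D(0,\gamma_R)$. Apply~\eqref{eq:lln-low} and Proposition~\ref{prop:lower}(i) along $R=2^j$. The Borel--Cantelli lemma and monotonicity in $R$ give
\begin{equation}\label{eq:lln}
\lim_{R\to\infty}\frac{Y(0;1,R)}{\log R}=\frac1\mu\qquad\text{almost surely.}
\end{equation}
By~\eqref{eq:An}, the set $A_n$ leaves $B(0,R)$ if and only if $Y(0;1,R)\le n-1$. This proves the first limit in~\eqref{eq:ball}.

Next let $|x|\to\infty$. By (P3),
\[
D(0,x)\ge Y(0;1,|x|/2)+Y(x;1,|x|/2).
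\]
By~\eqref{eq:lln-low}, the right side is at least $(2/\mu-o(1))\log|x|$ in probability. For the converse, fix $\eta>0$ and let $R=\lceil|x|^{1+\eta}\rceil$. By (P1), with probability tending to $1$, some loop in $\{2|x|<|z|<R\}$ surrounds $0$. Every path from $0$ or from $x$ to $\gamma_R$ meets this loop, so
\[
D(0,x)\le D(0,\gamma_R)+D(x,\gamma_R)+2.
\]
By Proposition~\ref{prop:lower}(i), this is at most $2(1+\eta)^2\mu^{-1}\log|x|+C$ with probability tending to $1$. Since $\eta$ is arbitrary, the last statement of Theorem~\ref{thm:ball} follows.

\subsection{Upper bound on the volume}

Fix $\eta\in(0,\lambda)$. For $j\ge1$ let $V_j=B(0,2^{j+1})\setminus B(0,2^j)$. If $v\in V_j$, then by (P3),
\[
D(0,v)\ge Y(0;1,2^{j-1})+Y(v;1,2^{j-1}).
\]
Therefore
\[
|A_n\cap V_j|\le e^{an}\,e^{-aY(0;1,2^{j-1})}\,Z_j,\qquad\text{where }Z_j=\sum_{v\in V_j}e^{-aY(v;1,2^{j-1})}.
\]
By~\eqref{eq:laplace}, $\E[Z_j]\le C2^{j(2-\lambda+\eta)}$. By Markov's inequality and the Borel--Cantelli lemma, almost surely $Z_j\le2^{j(2-\lambda+2\eta)}$ for all large $j$. By~\eqref{eq:lln} and the identity $a/\mu=2-\lambda$, almost surely $e^{-aY(0;1,2^{j-1})}\le2^{-j(2-\lambda-\eta)}$ for all large $j$.

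It follows that $|A_n\cap V_j|\le e^{an}2^{3\eta j}$ for all $n$ and all $j$ larger than a random constant. By the first limit in~\eqref{eq:ball}, for large $n$ the set $A_n$ meets $V_j$ only if $2^j\le e^{2\mu n}$. Summing over $j$ and letting $\eta\to0$, we obtain
\[
\limsup_{n\to\infty}\frac1n\log|A_n|\le a\qquad\text{almost surely.}
\]

\subsection{Lower bound on the volume}

We first show that, with probability $s^{-o(1)}$, a loop of size $s$ has the expected number of vertices close to it in the loop distance. For $\zeta>0$, let $F_\zeta(y,s)$ be the following event. There is a loop $\ell$ in $\{s<|z-y|<2s\}$ that surrounds $y$, such that at least $s^{\beta-\zeta}$ vertices $x\in B(y,s/4)$ satisfy $D(x,\ell)\le(b+\zeta)\log s$. Paths can be stopped when they first hit $\ell$, so this event depends only on the pairings in $B(y,2s)$.

\begin{lemma}\label{lem:trial}
For every $\zeta>0$, we have $\PP[F_\zeta(y,s)]\ge s^{-\zeta}$ for all large $s$.
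\end{lemma}

\begin{proof}
Let $\ell$ be the outermost loop that surrounds $y$ and is contained in $\{|z-y|<2s\}$. By (P1), with probability at least $c$ this loop exists and lies in $\{s<|z-y|<2s\}$. Condition on $\ell=\gamma$ for such a curve $\gamma$. Let $U$ be the component of $\C\setminus\gamma$ containing $y$. The event $\{\ell=\gamma\}$ does not depend on the pairings in $U$, and for $x\in U$ the variable $D(x,\gamma)$ depends only on those pairings. We may therefore compute under the original product measure, with $\gamma$ deterministic.

Let $\eta>0$ be small. In this proof the constants in $O(\eta)$ are absolute. Set $m=(b+\eta)\log(3s)$ and
\[
Z=\#\{x\in B(y,s/4):D(x,\gamma)\le m\}.
\]
Proposition~\ref{prop:lower}(ii) with $R=3s$ gives
\begin{equation}\label{eq:first}
\E[Z]\ge s^{\beta-O(\eta)}.
\end{equation}

Now let $x,x'\in B(y,s/4)$ be distinct, and let $\rho=|x-x'|$. Define
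\[
Y_1=Y(x;1,\rho/2),\qquad Y_2=Y(x;2\rho,s/2),\qquad Y_3=Y(x';1,\rho/2).
\]
The three annuli are disjoint. By (P3) these variables are independent, $D(x,\gamma)\ge Y_1+Y_2$, and $D(x',\gamma)\ge Y_3$. Hence~\eqref{eq:laplace} gives
\[
\PP[D(x,\gamma)\le m,\ D(x',\gamma)\le m]\le e^{2am}\prod_{i=1}^3\E[e^{-aY_i}]\le Ce^{2am}(\rho s)^{-\lambda+\eta}.
\]
Summing over pairs of distinct vertices gives at most $Ce^{2am}s^{4-2\lambda+2\eta}$. By~\eqref{eq:laplace} again, the diagonal terms contribute at most $Ce^{am}s^{2-\lambda+\eta}$, which is smaller. By~\eqref{eq:beta},
\begin{equation}\label{eq:second}
\E[Z^2]\le s^{2\beta+O(\eta)}.
\end{equation}
The Paley--Zygmund inequality,~\eqref{eq:first} and~\eqref{eq:second} show that $Z\ge s^{\beta-O(\eta)}$ with probability at least $s^{-O(\eta)}$, uniformly in $\gamma$. It remains to take $\eta$ small in terms of $\zeta$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:ball}]
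Let $c_0$ be the constant $c$ of Proposition~\ref{prop:lower}(i) for $\eta=1$. Fix $\eta\in(0,\frac12)$, and then $\zeta>0$ with $2\zeta<\min(1,c_0)\,\eta$. For large $r$, set
\[
s=r^{1-\eta},\qquad R=\lceil r^{1+\eta}\rceil,\qquad J=\lceil r^{2\zeta}\rceil.
\]
Since $J=o((r/s)^2)$, we can choose vertices $y_1,\dots,y_J$ such that the disks of radius $2s$ around them are disjoint and contained in $\{|z|<r\}$. Each of the following four events fails with probability at most $Cr^{-c}$, where $c$ and $C$ depend on $\eta$ and $\zeta$.
\begin{enumerate}[(1)]
\item $F_\zeta(y_j,s)$ holds for some $j$. These events are independent, so by Lemma~\ref{lem:trial} the failure probability is at most $\exp(-r^\zeta)$.
\item For every $j$, we have $D(B(y_j,s),\gamma_R)\le4\eta\mu^{-1}\log r+C$. By Proposition~\ref{prop:lower}(i), the failure probability is at most $CJr^{-2c_0\eta}\le Cr^{-c_0\eta}$.
\item Some loop $\ell^*$ in $\{r<|z|<R\}$ surrounds $0$. This follows from (P1).
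\item $D(0,\gamma_R)\le(1+\eta)^2\mu^{-1}\log r+C$. This follows from Proposition~\ref{prop:lower}(i).
\end{enumerate}
Suppose that all four events hold. Take $j$ as in (1), and let $\ell$ be the loop given by $F_\zeta(y_j,s)$. An optimal path in (4) meets $\ell^*$. An optimal path in (2) meets both $\ell$ and $\ell^*$. Join these two paths along $\ell^*$, and continue along $\ell$ to the paths given by $F_\zeta(y_j,s)$. The junctions add at most $4$ to the cost.

Thus there is an absolute constant $C_1$ such that, for large $r$, at least $r^{\beta-C_1\eta}$ vertices $x$ satisfy
\[
D(0,x)+1\le(\mu^{-1}+b+C_1\eta)\log r.
\]
Given $n$, choose $r$ so that the right side equals $n$. The failure probability is then exponentially small in $n$. By~\eqref{eq:An} and the Borel--Cantelli lemma, almost surely
\[
\liminf_{n\to\infty}\frac1n\log|A_n|\ge\frac{\beta-C_1\eta}{\mu^{-1}+b+C_1\eta}.
\]
By~\eqref{eq:beta}, the right side tends to $a=\mu d_*$ as $\eta\to0$. Together with the upper bound, this proves the second limit in~\eqref{eq:ball}.
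\end{proof}

\end{document}
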